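\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\mC}{\mathcal C}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\newcommand{\mS}{\mathcal S}
\newcommand{\mU}{\mathcal U}
\newcommand{\mV}{\mathcal V}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{\textbf{Finite entropy for the Euler equation, water waves\\ and quasi-linear Hamiltonian PDEs}}
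\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
We prove that the two-dimensional Euler equation has finite topological entropy on every bounded set of a Sobolev space of high order, with a bound that persists uniformly in the inviscid limit. We also prove finiteness for water waves in any dimension, for Hamiltonian equations of KdV type, for quasi-linear wave equations and for nonlinear Schr\"odinger equations. The solutions need not be small, and the invariant sets may have infinite dimension. The proof combines a counting argument, based on noisy observations of the solution, with the construction of metrics which the linearized flow preserves up to a trace class error.
\end{small}

\section{Introduction and main results}

A smooth flow on a compact manifold has finite entropy, by a theorem of Kushnirenko \cite{Ku}: it produces information at a rate which stays bounded as the resolution of the observer increases. The bound is proportional to the dimension, so it says nothing about PDEs. For dissipative PDEs finiteness is nevertheless classical, because dissipation contracts all but finitely many directions. In this paper we prove finiteness for several basic \emph{conservative} equations.

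Consider an equation $u_t=F(u)$ on $\T^d:=(\R/2\pi\mathbb Z)^d$ and a set $\mU$ of smooth functions. A \emph{trajectory of length $T$ in $\mU$} is a smooth solution on $[0,T]\times\T^d$ with $u(t)\in\mU$ for all $t$. Let $\mN(T,\rho)$ be the largest number of such trajectories satisfying pairwise $\max_t\|u(t)-u'(t)\|_{L^2}>\rho$. The \emph{entropy} of $\mU$ is
\begin{equation}\label{def h}
h(\mU):=\sup_{\rho>0}\ \limsup_{T\to\infty}\frac1T\log\mN(T,\rho).
\end{equation}
This is the entropy of the evolution in function space, not of the motion of fluid particles. We do not require $\mU$ to be invariant, or the solutions to be global.

Our first model is the vorticity equation on $\T^2$,
\begin{equation}\label{euler}
\om_t+\mathbf u\cdot\nabla\om=\nu(\Delta\om+f),\qquad \mathbf u:=\nabla^\perp\Delta^{-1}\om,\qquad \nu\in[0,1],
\end{equation}
where $\om$ and the smooth function $f(x)$ have zero average. For $\nu=0$ it is the Euler equation. For $\nu>0$ it is the Navier--Stokes equation, with the force scaled as in Kolmogorov's problem.

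The second model is the water waves system on $\T^d$, with depth $\mathtt h\in(0,\infty)$, unit gravity and surface tension $\kappa\ge0$:
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac{|\nabla\psi|^2}2+\frac{(1+|\nabla\eta|^2)B^2}2+\kappa\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}-c(t).
\end{equation}
Here $G(\eta)$ is the Dirichlet--Neumann operator of the domain $\{-\mathtt h<y<\eta(x)\}$, the constant $c(t)$ keeps the average of $\psi$ equal to zero, and
\[
B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V:=\nabla\psi-B\nabla\eta,\qquad \mathfrak a:=1+B_t+V\cdot\nabla B .
\]
Using \eqref{ww} to express $B_t$, we regard the Taylor coefficient $\mathfrak a$ as a function of $(\eta,\psi)$.

Finally we consider the Hamiltonian equations
\begin{align}
u_t&=\pa_x\nabla H(u),\qquad H(u):=\int_\T W(x,u,\pa_xu,\dots,\pa_x^ku)\,dx,\label{kdv}\\
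u_{tt}&=\dv\big(\pa_pW(x,u,\nabla u)\big)-\pa_uW(x,u,\nabla u),\qquad x\in\T^d,\label{nlw}\\
\ii u_t&=-\Delta u+(\pa_{u_1}W+\ii\pa_{u_2}W)(x,u_1,u_2),\qquad u=u_1+\ii u_2,\quad x\in\T^d.\label{nls}
\end{align}
The density $W$ is an arbitrary smooth real function, except that in \eqref{nlw} the matrix $\pa_{pp}W$ is positive definite. The phase space variable for \eqref{nlw} is $(u,u_t)$.

\smallskip
Can the bounded smooth solutions of these equations carry infinite entropy? Compactness does not exclude it. At resolution $\rho$ one sees a number of Fourier modes which diverges as $\rho\to0$, and none of them is damped. The following theorems show that the answer is negative.

\begin{theorem}[Euler equation and inviscid limit]\label{thm:euler}
There is $s_0$ with the following property. For all $R>0$ and $f$ there is $\Lambda=\Lambda(R,f)<\infty$ such that, for every $\nu\in[0,1]$, the set $\mU$ of smooth vorticities with $\|\om\|_{H^{s_0}}\le R$ satisfies $h(\mU)\le\Lambda$ for \eqref{euler}.
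\end{theorem}

\begin{theorem}[Water waves]\label{thm:ww}
For every $d\ge1$ there is $s_0$ with the following property. Given $R>0$, let $\mU$ be the set of smooth $(\eta,\psi)$ with
\[
\|(\eta,\psi)\|_{H^{s_0}}\le R,\qquad \mathtt h+\eta\ge1/R,\qquad\text{and, if }\kappa=0,\quad\mathfrak a\ge1/R .
\]
Then $h(\mU)<\infty$ for \eqref{ww}.
\end{theorem}

\begin{theorem}[Hamiltonian PDEs]\label{thm:ham}
For each of \eqref{kdv}, \eqref{nlw}, \eqref{nls} there is $s_0$, depending only on $k$ or $d$, such that every set of smooth functions which is bounded in $H^{s_0}$ has finite entropy.
\end{theorem}

We recall the earlier work. Ruelle's inequality \cite{Ru78}, which bounds entropy by Lyapunov exponents, was extended to infinite dimension by Thieullen \cite{Th} and Li--Shu \cite{LS}; see Blumenthal--Young \cite{BY} for the corresponding equality, and Collet--Eckmann \cite{CE} for parabolic equations on unbounded domains. These results rest on compactness or asymptotic compactness of the linearized flow. For the two-dimensional Navier--Stokes equation, Ruelle \cite{Ru82} and Lieb \cite{Li} bounded the entropy by $C\nu^{-1}$ times the mean enstrophy. None of this applies without dissipation. For instance, the essential spectrum of the linearized Euler operator in a Sobolev space is a vertical band \cite{SL}.

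In the conservative case much work has gone into constructing invariant sets. Quasi-periodic tori were found by Crouseilles--Faou \cite{CF} for the Euler equation, by Baldi--Berti--Montalto \cite{BBM} for equations of the form \eqref{kdv}, and by Baldi--Berti--Haus--Montalto \cite{BBHM} for water waves. Torres de Lizaur \cite{TdL} obtained positive entropy for the Euler equation on a manifold of high dimension. We know of no previous upper bound for the entropy of general smooth invariant sets of these models.

Some remarks on the statements are in order.
\begin{enumerate}
\item Let $K$ be an invariant set which is compact in $C^\infty$; for water waves assume that $\mathtt h+\eta$ and, if $\kappa=0$, $\mathfrak a$ are positive on $K$. Then $K$ lies in one of the above sets $\mU$, and $h(K)$ is the usual topological entropy of the flow on $K$ \cite{Wa}. Hence this entropy is finite, and so is the Kolmogorov--Sinai entropy of every invariant measure on $K$.

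\item \emph{Smoothness alone is not enough.} The equation $u_t=\sin^2x\,u_x-\cos x\,u$ on $\T$ has the solutions
\[
u=e^{-1/\sin x}\,\phi(t-\cot x)\ \text{ on }(0,\pi),\qquad u=0\ \text{ elsewhere}.
\]
Take $\phi=\sum_nc_n\chi(\cdot-n)$, with $c_n\in[0,1]$ and $\chi$ a bump function supported in $(0,1)$. These solutions are bounded in every $H^s$, uniformly in $t$. Choosing $c_n\in\{1/l,2/l,\dots,1\}$ gives $\mN(T,c/l)\ge l^T$ for all $l$, with $c>0$ fixed. So, by linearity, every Sobolev ball has infinite entropy. This is linear chaos in the sense of \cite{DSW}. Coupled with its adjoint, the equation is even Hamiltonian.

\item \emph{``Finite'' cannot be replaced by ``zero''} in Theorem \ref{thm:ham}. Let $E=\{u_c:c\in\R^4\}$ be the kernel of $\mathcal P:=(\pa_x^2+1)(\pa_x^2+4)$, parametrized linearly, and let $u_{c(x,u)}$ be the element of $E$ with the same $3$-jet at $x$ as $u$. Given $\mathsf H\in C^\infty(\R^4)$, put $H_0(u):=\frac1{2\pi}\int\mathsf H(c(x,u))\,dx$. Choose a smooth $\ell$ with $\nabla H_0(u_c)-\mathcal P\ell(\cdot,c)\in E$. For $H:=H_0-\int\ell(x,c(x,u))\,\mathcal Pu\,dx$, the space $E$ is invariant under \eqref{kdv} and carries the flow of $\mathsf H$. This flow may have horseshoes.

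\item Theorem \ref{thm:euler} removes the factor $\nu^{-1}$ from the Ruelle--Lieb bound, at the price of a stronger norm. Thus the entropy of \eqref{euler} can diverge as $\nu\to0$ only if the $H^{s_0}$ norm does. See \cite{CTB} for numerical evidence of divergence in turbulent regimes.

\item We have not optimized $s_0$. The three-dimensional Euler equation is not covered by our method.
\end{enumerate}

The proof has two parts, one nonlinear and one linear.

\medskip\noindent
\emph{From traces to entropy.} We look for scalar products $q_u$ whose derivative along the linearized flow has a positive part of bounded trace. In finite dimension such a trace bounds the entropy; see Pogromsky--Matveev \cite{PM}, and Constantin--Foias \cite{CoF} for trace estimates in dissipative PDEs. The usual proof covers the image of a small ball by balls, and loses a constant factor for every non-contracting direction at each step. Here that loss is infinite.

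We avoid coverings. We pick one of the separated trajectories at random and observe it with a very small Gaussian noise. As in the Kalman filter \cite{Ka}, each observation lowers a regularized log-determinant of the conditional covariance by twice the information gained, up to a small error. The dynamics can raise this quantity only at the rate given by the trace. Thus the neutral directions cost nothing, and the loss of derivatives is absorbed by smoothness. This gives Theorem \ref{thm:abs}, proved in section \ref{sec:count}. For related links between entropy and state estimation see Kawan--Y\"uksel \cite{KY}.

\medskip\noindent
\emph{Reduction of the linearized operator.} For \eqref{kdv} the right metric is the $H^{-1/2}$ norm (section \ref{sec:kdv}). For water waves, \eqref{nlw} and \eqref{nls} we decouple positive and negative frequencies, one order at a time (section \ref{sec:ww}). As in the reduction of \cite{BBM}, it is the Hamiltonian structure which removes the terms that could cause growth. We organize the steps as a Riccati equation, in the manner of Junker \cite{Ju} and G\'erard--Wrochna \cite{GW} for Klein--Gordon fields.

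\medskip\noindent
\emph{A metric along the level lines of the vorticity.} The Euler equation has no dispersion, and in the $L^2$ norm of the vorticity the error is of order $-2$, which just fails to be of trace class. We use instead an $H^{-1/2}$ norm \emph{along the level lines of $\om$}, which the flow transports (section \ref{sec:euler}). The error is then concentrated on frequencies nearly normal to these lines, and its trace converges.

\paragraph{Notation.}
We write $\|\ \|_s$ for the $H^s$ norm and $(\cdot,\cdot)$ for the bilinear $L^2$ pairing, both with normalized measure. Moreover $\la\xi\ra:=(1+|\xi|^2)^{1/2}$ and $\la D\ra:=(1-\Delta)^{1/2}$. For a symmetric bilinear form $q$ we put $q(v):=q(v,v)$. The trace and Hilbert--Schmidt norms are $\|\ \|_{\rm tr}$ and $\|\ \|_{\rm HS}$. Constants $C,c>0$ may depend on the equation and on $R$, but not on $T$, $\nu$ or the point of $\mU$.

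\section{Functional setting}

Let $\mC:=C^\infty(\T^d,\R^n)$, and let $\mO\subset\mC$ be convex and open.

\paragraph{Regular families.}
We use the symbol classes $S^k=S^k_{1,0}$ on $\T^d$ and the corresponding operators $OPS^k$, see \cite{Ta}. The transpose $A^T$ refers to $(\cdot,\cdot)$, and $A$ is \emph{symmetric} if $A^T=A$.

\begin{definition}
A smooth map $A$ from $\mO$ into $C^\infty$, $S^k$ or $OPS^k$ is \emph{regular} if, for every seminorm $|\ |$ and every $l\ge0$, there is $\sigma$ such that
\[
|d^lA(u)[v_1,\dots,v_l]|\le C(\|u\|_\sigma)\,\|v_1\|_\sigma\cdots\|v_l\|_\sigma ,
\]
with $C(\cdot)$ nondecreasing. We denote by $\mR^k$ the regular maps into $OPS^k$.
\end{definition}

By symbolic calculus, $\mR^k\mR^{k'}\subset\mR^{k+k'}$ and $[\mR^k,\mR^{k'}]\subset\mR^{k+k'-1}$. Modulo one order less, composition multiplies the symbols and transposition changes $\xi$ into $-\xi$. If $F$ is regular and $A\in\mR^k$, then $\dot A:=dA[F]\in\mR^k$; this is the time derivative of $A$ along solutions. Each of our proofs uses finitely many seminorms, and the corresponding indices $\sigma$ do not depend on $R$. The index $s_0$ is always taken larger than all of them.

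\paragraph{The abstract entropy bound.}
Let $\mU\subset\mC$ and $F:\mU\to\mC$. For $u\in\mU$, let $L_u:\mC\to\mC$ be linear and let $q_u$ be a scalar product on $\mC$. Along a trajectory $u(t)$ we define
\begin{equation}\label{def r}
r(v):=\pa_t\big(q_{u(t)}(v)\big)+2q_{u(t)}(L_{u(t)}v,v).
\end{equation}
Equivalently, $r(v)$ is the derivative of $q_{u}(v)$ when $\dot v=L_uv$ at the time considered. We make the following hypotheses, for some integers $m\ge0$ and $\mu\ge\max\{m,d\}$, and for all $u,u'\in\mU$, $v\in\mC$.
\begin{itemize}
\item[(H1)] $\|F(u)\|_0\le C$, $\ \|F(u')-F(u)\|_0\le C\|u'-u\|_\mu$, and
\[
\|F(u')-F(u)-L_u(u'-u)\|_m\le C\|u'-u\|_\mu^2 .
\]
\item[(H2)] $c\|v\|_{-m}^2\le q_u(v)\le C\|v\|_m^2$ and $|q_u(v)-q_{u'}(v)|\le C\|u-u'\|_\mu\|v\|_\mu^2$.
\item[(H3)] There is $\Lambda\ge0$ such that, at each time of each trajectory in $\mU$, the derivative in \eqref{def r} exists, and $\sum_kr(e_k)\le2\Lambda$ for every finite $q_u$-orthonormal family $(e_k)$ in $\mC$.
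\end{itemize}

\begin{theorem}[Entropy bound]\label{thm:abs}
If $\mU$ is bounded in $H^{13\mu}$ and {\rm(H1)--(H3)} hold, then $h(\mU)\le\Lambda$.
\end{theorem}

No solvability of the linearized equation is assumed. If $F$ is regular on $\mO\supset\mU$ and $L_u=dF(u)$, then (H1) follows from Taylor's formula, for $\mu$ and $s_0$ large. To verify (H3) we shall use the next lemma.

\begin{lemma}\label{lem:bessel}
Let $q$ be a scalar product on $\mC$, and let $(e_k)$ be $q$-orthonormal.

$(i)$ If $J$ is linear and $\|Jv\|_\sigma^2\le Cq(v)$, then $\sum_k\|Je_k\|_{\sigma-d}^2\le C'$.

$(ii)$ If $\ell$ is linear, $|\ell(v)|^2\le Cq(v)$ and $q(e)\le C$, then $\sum_k|\ell(e_k)q(e,e_k)|\le C$.
\end{lemma}

\begin{proof}
By Bessel's inequality the Fourier coefficients satisfy $\sum_k|(Je_k)_j|^2\le C\la j\ra^{-2\sigma}$. Since $\sum_j\la j\ra^{-2d}<\infty$, this gives $(i)$. Item $(ii)$ follows from the Cauchy--Schwarz and Bessel inequalities.
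\end{proof}

\section{Counting trajectories}\label{sec:count}

In this section we prove Theorem \ref{thm:abs}. We denote by $H(\cdot)$ the Shannon entropy and by $I(\cdot\,;\cdot)$ the mutual information, see \cite{CT}.

\subsection{A regularized determinant}

Let $V$ be a random vector taking finitely many values in $\mC$, let $P$ be its covariance, and let $q\ge0$ be a quadratic form. In a basis of any finite-dimensional space containing these values, $P$ and $q$ are nonnegative matrices. We set
\[
\Phi(P,q):=\log\det(I+Pq)=\log\det(I+\tilde q),\qquad\tilde q:=P^{1/2}qP^{1/2}.
\]
This number does not depend on the choices. It is nonnegative, and it is nondecreasing and concave in each argument.

\begin{lemma}\label{lem:det}
Let $q,q',b\ge0$ be quadratic forms.

$(i)$ If $q'\le q+b$, then $\Phi(P,q')\le\Phi(P,q)+\E\,b(V-\E V)$.

$(ii)$ If $b\le\varkappa q$ and $b$ has rank at most $D$, then $\Phi(P,q+b)\le\Phi(P,q)+\varkappa D$.

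$(iii)$ Let $\Pi$ be a finite-rank $L^2$-orthogonal projector, and $\Xi$ a standard Gaussian vector in its range, independent of $V$. Let $Y:=\Pi V+\e\Xi$, let $P_Y$ be the conditional covariance of $V$ given $Y$, and let $b(v):=\e^{-2}\|\Pi v\|_0^2$. Then
\[
2I(V;Y)+\E\,\Phi(P_Y,q)\le\Phi(P,q+b).
\]
\end{lemma}

\begin{proof}
We have $\Phi(P,q+b)-\Phi(P,q)=\log\det(I+Q)\le\operatorname{tr}Q$, where
$Q:=(I+\tilde q)^{-1/2}\,\tilde b\,(I+\tilde q)^{-1/2}$.
In general $\operatorname{tr}Q\le\operatorname{tr}\tilde b=\E\,b(V-\E V)$. In case $(ii)$, $Q$ has norm at most $\varkappa$ and rank at most $D$.

We turn to $(iii)$. Gaussian laws maximize the differential entropy for a given covariance, so $2I(V;Y)\le\Phi(P,b)$. The matrix $\E P_Y$ is at most the error covariance of the best affine estimator of $V$, which is $P^+:=P^{1/2}(I+\tilde b)^{-1}P^{1/2}$. By Jensen's inequality,
\[
\E\,\Phi(P_Y,q)\le\Phi(P^+,q)=\log\det\big(I+(I+\tilde b)^{-1}\tilde q\big)=\Phi(P,q+b)-\Phi(P,b).\qedhere
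\]
\end{proof}

\begin{lemma}\label{lem:evol}
Let $U$ be a random trajectory in $\mU$ with finitely many values, and let $P(t)$ be the covariance of $U(t)$. For every trajectory $u$ in $\mU$ and every $\lambda>0$,
\[
\frac d{dt}\Phi\big(P(t),\lambda q_{u(t)}\big)\le2\Lambda+C\lambda\big(\E\|U(t)-u(t)\|_\mu^4\big)^{3/4}.
\]
\end{lemma}

\begin{proof}
Let $U$ take the values $u_\alpha$ with probabilities $p_\alpha$, and put $v_\alpha:=\sqrt{p_\alpha}\,(u_\alpha-\E U)$. Then $\Phi=\log\det(I+\lambda\Gamma)$, where $\Gamma_{\alpha\beta}:=q_u(v_\alpha,v_\beta)$. By (H2) and (H3), $\Gamma$ is Lipschitz and differentiable in $t$. Set $\mathsf R(u'):=F(u')-F(u)-L_u(u'-u)$. Then
\[
\dot v_\alpha=L_uv_\alpha+w_\alpha,\qquad w_\alpha:=\sqrt{p_\alpha}\,\big(\mathsf R(u_\alpha)-\E\,\mathsf R(U)\big).
\]
Variances are bounded by second moments, so (H1) and (H2) give
\begin{equation}\label{moments}
\sum_\alpha q_u(v_\alpha)\le C\,\E\|U-u\|_\mu^2,\qquad\sum_\alpha q_u(w_\alpha)\le C\,\E\|U-u\|_\mu^4 .
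\end{equation}
Fix a time. Applying one constant orthogonal matrix to both families $(v_\alpha)$ and $(w_\alpha)$, we may assume that $\Gamma$ is diagonal at that time. This changes neither $\Phi$ nor the sums in \eqref{moments}. Then
\[
\frac{d\Phi}{dt}=\sum_\alpha\frac{\lambda}{1+\lambda q_u(v_\alpha)}\big(r(v_\alpha)+2q_u(w_\alpha,v_\alpha)\big).
\]
The terms with $r(v_\alpha)>0$ contribute at most $\sum r(v_\alpha)/q_u(v_\alpha)\le2\Lambda$, by (H3). The terms containing $w_\alpha$ are estimated by \eqref{moments} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abs}}

Fix $\rho>0$ and a large integer $N$. Let $\Pi$ be the projector on the Fourier modes with $\la j\ra\le N$, and define
\begin{equation}\label{scales}
M:=N^\mu,\qquad\e:=M^{-13},\qquad\delta:=M^{-11},\qquad\lambda:=M^{31},\qquad\text{so that}\quad\lambda\delta^3=M^{-2}.
\end{equation}
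In this proof the constants do not depend on $N$. The rank of $\Pi$ is $D\le CM$.

Let $\mS$ be a finite $\rho$-separated set of trajectories of length $T$, and let $U$ be uniformly distributed on $\mS$. At the times $t_n:=n/M$, $0\le n\le K:=\lfloor MT\rfloor$, we observe
\[
Y_n:=\Pi U(t_n)+\e\,\Xi_n ,
\]
where the $\Xi_n$ are standard Gaussian vectors in the range of $\Pi$, independent of each other and of $U$. Let $\mF_n$ be the $\sigma$-algebra generated by $Y_0,\dots,Y_n$. Let $P_n(t)$ be the conditional covariance of $U(t)$ given $\mF_n$, and set
\[
\Phi_n(t):=\E\,\Phi\big(P_n(t),\lambda q_{U(t)}\big).
\]
Finally, let $U^{(n)}$ be a trajectory drawn from the conditional law of $U$ given $\mF_n$. Given $\mF_n$, we take it independent of $U$ and of all the noises.

\smallskip\noindent
{\sc Step 1:} \emph{the conditional laws are concentrated.} Let $v$ be the difference of two trajectories. The bound in $H^{13\mu}$ gives
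\[
\|v\|_0\le\|\Pi v\|_0+C\e,\qquad\|v\|_\mu\le CM(\|v\|_0+\e).
\]
By (H1), $\|\dot v\|_0\le CM(\|v\|_0+\e)$. Gronwall's lemma then yields $\|v(t)\|_\mu\le CM(\|\Pi v(t_n)\|_0+\e)$ for $t_n\le t\le t_n+1/M$.

The pair $(U^{(n)},Y_n)$ has the same law as $(U,Y_n)$. Therefore both $Y_n-\Pi U(t_n)$ and $Y_n-\Pi U^{(n)}(t_n)$ are distributed as $\e\Xi_n$. Since $\E\|\Xi_n\|_0^4\le3D^2$, we obtain
\begin{equation}\label{conc}
\E\|U(t)-U^{(n)}(t)\|_\mu^4\le C\delta^4,\qquad t\in[t_n,t_n+1/M]\cap[0,T].
\end{equation}

\noindent
{\sc Step 2:} \emph{between two observations.} Apply Lemma \ref{lem:evol} to the conditional law of $U$ given $\mF_n$, for each $u\in\mS$. Then average over $u$ with this same law, and take expectations. By Jensen's inequality, \eqref{conc} and \eqref{scales},
\begin{equation}\label{step2}
\Phi_n(t_{n+1})\le\Phi_n(t_n)+(2\Lambda+CM^{-2})/M .
\end{equation}

\noindent
{\sc Step 3:} \emph{one observation.} In this step everything is evaluated at $t_{n+1}$. By (H2), for each $u\in\mS$,
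\[
b(v):=\e^{-2}\|\Pi v\|_0^2\le M^{28}\|v\|_{-m}^2\le CM^{-3}\lambda\,q_u(v).
\]
We apply Lemma \ref{lem:det}-$(iii)$ and $(ii)$ conditionally on $\mF_n$, with $q=\lambda q_u$, and then average over $u=U^{(n)}$. This is legitimate because $U^{(n)}$ is conditionally independent of $(U,Y_{n+1})$. Since $D\le CM$, we get
\[
2I(U;Y_{n+1}\,|\,\mF_n)+\E\,\Phi(P_{n+1},\lambda q_{U^{(n)}})\le\Phi_n(t_{n+1})+CM^{-2}.
\]
Next we replace $q_{U^{(n)}}$ by $q_U$. By (H2) and Lemma \ref{lem:det}-$(i)$, this costs at most
\[
C\lambda\,\E\Big(\|U-U^{(n)}\|_\mu\ \E\big[\|U-U^{(n+1)}\|_\mu^2\,\big|\,\mF_{n+1}\big]\Big)\le C\lambda\delta^3=CM^{-2},
\]
where we used \eqref{conc} for $n$ and for $n+1$. Together with \eqref{step2}, this gives
\[
2I(U;Y_{n+1}\,|\,\mF_n)+\Phi_{n+1}(t_{n+1})\le\Phi_n(t_n)+(2\Lambda+CM^{-1})/M .
\]
We have $\Phi_K\ge0$. Also $2I(U;Y_0)+\Phi_0(0)\le C\lambda$, by Lemma \ref{lem:det} and the boundedness of $\mU$. Summing over $n$ and using the chain rule for mutual information,
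\begin{equation}\label{info}
I(U;Y_0,\dots,Y_K)\le C\lambda+(\Lambda+CM^{-1})T .
\end{equation}

\noindent
{\sc Step 4:} \emph{the observations almost determine the trajectory.} Take $N$ large, depending on $\rho$. Since $F$ is bounded, any two distinct $u,u'\in\mS$ satisfy $\|\Pi(u-u')(t_n)\|_0>\rho/2$ for some $n$. Partition $\mU$ into $J=J(\rho)<\infty$ cells of $L^2$-diameter at most $\rho/2$. Put $W_n:=0$ if $\e\|\Xi_n\|_0\le\rho/4$. Otherwise let $W_n\in\{1,\dots,J\}$ be the label of the cell containing $U(t_n)$.

Two trajectories compatible with the same values $(Y_n,W_n)_{n\le K}$ satisfy $\|\Pi(u-u')(t_n)\|_0\le\rho/2$ for all $n$, so they coincide. Moreover
\[
p:=\mathbb P(W_n\ne0)\le16\,\e^2D\rho^{-2}\le M^{-4},\qquad H(W_n)\le p\log(eJ/p)\le M^{-2},
\]
for $N$ large. Hence, by \eqref{info},
\[
\log|\mS|=H(U)\le I(U;Y_0,\dots,Y_K)+\sum_{n=0}^KH(W_n)\le CM^{31}+(\Lambda+CM^{-1})T .
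\]
We divide by $T$, let $T\to\infty$, and then let $N\to\infty$. \qed

\section{Equations of KdV type}\label{sec:kdv}

We prove Theorem \ref{thm:ham} for \eqref{kdv}. The vector field is regular on $\mC$, and $L_u=\pa_xG_u$, where the Hessian $G_u$ of $H$ is a symmetric differential operator of order at most $2k$. We take the constant metric
\[
q(v):=\sum_{j\in\mathbb Z}\frac{|v_j|^2}{\max\{1,|j|\}},
\]
which satisfies (H2) with $m=1$. Let $\mathcal H$ be the Fourier multiplier $-\ii\operatorname{sign}j$. Then
\[
r(v)=2(G_uv,\mathcal Hv)=([G_u,\mathcal H]v,v).
\]
The $(j,j')$ entry of $[G_u,\mathcal H]$ vanishes if $jj'>0$. Otherwise $|j-j'|=|j|+|j'|$. The coefficients of $G_u$ are bounded in $H^{2k+6}$ for $s_0$ large, so this entry is then $O(\la j\ra^{-3}\la j'\ra^{-3})$. Thus $|r(v)|\le C\|v\|_{-2}^2$, and (H3) follows from Lemma \ref{lem:bessel}-$(i)$ with $J=I$, $\sigma=-1/2$. Theorem \ref{thm:abs} applies. \qed

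\section{Reduction of the linearized operator for water waves}\label{sec:ww}

\subsection{Decoupling in decreasing orders}

Let $n=2$, let $F$ be regular on $\mO$, and let $\mU\subset\mO$ be bounded in $H^{s_0}$. We consider linear operators $L_u$ with the following structure.

\medskip\noindent
$\bullet$ {\sc Assumption.} There is a regular real function $B$ such that, along the trajectories in $\mU$ and in the variables $\zeta:=v_1$, $\phi:=v_2-Bv_1$, the equation $\dot v=L_uv$ reads
\begin{equation}\label{lin}
\dot\zeta=\mV^T\zeta+G\phi,\qquad\dot\phi=-A\zeta-\mV\phi .
\end{equation}
Here $\mV\in\mR^1$ is a real differential operator. The operators $G\in\mR^\alpha$, $A\in\mR^\beta$ are real and symmetric, with $\alpha,\beta\in[0,2]$ and $\alpha+\beta\ge1$. Moreover
\[
G-\Op(\mathsf g)\in\mR^{\alpha-1},\qquad A-\Op(\mathsf a)\in\mR^{\beta-1},
\]
where $\mathsf g,\mathsf a$ are positive and even in $\xi$, and $\mathsf g^{\pm1}$, $\mathsf a^{\pm1}$ are regular symbols of orders $\pm\alpha$, $\pm\beta$.

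\begin{proposition}\label{prop:red}
Under this assumption, for $\mu$ and $s_0$ large, there are scalar products $q_u$ satisfying {\rm(H2)} with $m=1$, and {\rm(H3)}.
\end{proposition}

Put $\gamma:=(\beta-\alpha)/2$ and $\tau:=(\alpha+\beta)/2\ge1/2$, so that $\gamma+\tau=\beta$ and $\gamma+\alpha=\tau$. For a complex operator $Z$ define
\[
\mathcal DZ:=\dot Z+\mV Z+Z\mV^T,\qquad\mE(Z):=\mathcal DZ+ZGZ+A .
\]
Since $\mV+\mV^T$ has order zero, $\mathcal DZ=\dot Z+[\mV,Z]+Z(\mV+\mV^T)$ has the same order as $Z$. If $Z$ is symmetric, so is $\mE(Z)$.

\begin{lemma}\label{lem:ric}
There are real symmetric $X,Y\in\mR^\gamma$ such that $\mE(X+\ii Y)\in\mR^{\gamma-2d}$ and, on $\mU$,
\begin{equation}\label{Ypos}
(Yv,v)\ge c\|v\|_{\gamma/2}^2\quad\text{for all real }v .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y_0$ be the symmetric part of $\Op(\sqrt{\mathsf a/\mathsf g})$, and let $Z_0:=\ii Y_0$. Then $\mathcal DZ_0$ has order $\beta-\tau$ and $Z_0GZ_0+A$ has order $\beta-1$. Hence $\mE(Z_0)\in\mR^{\beta-1/2}$.

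Suppose that $Z$ is symmetric, $Z-Z_0\in\mR^{\gamma-1/2}$, and $E:=\mE(Z)\in\mR^k$ with $k\le\beta-1/2$. Set
\[
Z':=\frac\ii4\,(E\Theta+\Theta^TE)\in\mR^{k-\tau}\subset\mR^{\gamma-1/2},\qquad\Theta:=\Op\big((\mathsf a\mathsf g)^{-1/2}\big).
\]
The operator $Z'$ is symmetric, and
\[
\mE(Z+Z')=\big[E+Z_0GZ'+Z'GZ_0\big]+\mathcal DZ'+(Z-Z_0)GZ'+Z'G(Z-Z_0)+Z'GZ' .
\]
The principal symbol of $Z_0G$ is $\ii\sqrt{\mathsf a\mathsf g}$, so the bracket has order $k-1$. The term $\mathcal DZ'$ has order $k-\tau$. The last three terms have order $(\gamma-1/2)+\alpha+(k-\tau)=k-1/2$. Thus $\mE(Z+Z')\in\mR^{k-1/2}$. After finitely many steps we reach $\mE(Z)\in\mR^{\gamma-2d}$.

Finally we add $\ii C_0\la D\ra^{\gamma-2d-\tau}$ to $Z$. This changes $\mE(Z)$ by an element of $\mR^{\gamma-2d}$. By G\aa rding's inequality, for $C_0$ large the imaginary part $Y$ of the resulting operator $X+\ii Y$ satisfies \eqref{Ypos}.
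\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
By \eqref{Ypos}, $Y:H^{\gamma/2}\to H^{-\gamma/2}$ is invertible, uniformly on $\mU$. By ellipticity, $Y^{-1}$ preserves smoothness. We define
\[
p:=\phi-X\zeta,\qquad y:=Y^{-1}p,\qquad q_u(v):=(Y\zeta,\zeta)+(Y^{-1}p,p).
\]
Then $q_u(v)$ is equivalent to $\|\zeta\|_{\gamma/2}^2+\|\phi\|_{-\gamma/2}^2$, and also to $\|(\zeta,y)\|_{\gamma/2}^2$. This gives the first part of (H2). The second part holds because $B,X,Y$ are regular on the convex set $\mO$, and by the resolvent identity for $Y^{-1}$.

Let $Q:=\mV+XG$, and write $\mE(X+\ii Y)=E_1+\ii E_2$ with $E_1,E_2$ real. Explicitly,
\[
E_1=\mathcal DX+XGX-YGY+A,\qquad E_2=\dot Y+QY+YQ^T .
\]
System \eqref{lin} becomes
\[
\dot\zeta=Q^T\zeta+Gp,\qquad\dot p=-Qp-YGY\zeta-E_1\zeta .
\]
Therefore
\begin{align*}
\tfrac d{dt}(Y\zeta,\zeta)&=(E_2\zeta,\zeta)+2(Y\zeta,Gp),\\
\tfrac d{dt}(Y^{-1}p,p)&=-(E_2y,y)-2(p,GY\zeta)-2(y,E_1\zeta).
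\end{align*}
The terms with $G$ cancel in the sum. Since $E_1,E_2\in\mR^{\gamma-2d}$, we get $|r(v)|\le C\|(\zeta,y)\|_{\gamma/2-d}^2$. Now (H3) follows from Lemma \ref{lem:bessel}-$(i)$ with $Jv=(\zeta,y)$ and $\sigma=\gamma/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ham} concluded]
Take $\mO=\mC$ and $B=0$. The linearization of \eqref{nlw} has the form \eqref{lin} with $\mV=0$, $G=I$, and $A$ the Hessian of $\int W$. Here $\alpha=0$, $\beta=2$, $\mathsf g=1$ and $\mathsf a=1+\pa_{pp}W\xi\cdot\xi$.

For \eqref{nls}, in the variables $(u_1,u_2)$, we have
\[
\mV=\pa_{u_1u_2}W,\qquad G=-\Delta+\pa_{u_2u_2}W,\qquad A=-\Delta+\pa_{u_1u_1}W,\qquad\mathsf g=\mathsf a=\la\xi\ra^2 .
\]
In both cases Proposition \ref{prop:red} and Theorem \ref{thm:abs} apply.
\end{proof}

\subsection{The Dirichlet--Neumann operator}

Let $\mO:=\{(\eta,\psi):\mathtt h+\eta>1/(2R)\}$, and set
\[
w:=1+|\nabla\eta|^2,\qquad\mathsf g:=\big(1+w|\xi|^2-(\nabla\eta\cdot\xi)^2\big)^{1/2}.
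\]
It is classical that $G(\eta)$ is a real symmetric pseudo-differential operator with principal symbol $\mathsf g$. We need a uniform version of this fact, which we derive from the standard factorization (see e.g.\ \cite{AM}).

\begin{lemma}\label{lem:DN}
$G(\eta)-\Op(\mathsf g)\in\mR^0$.
\end{lemma}

\begin{proof}
We work on the larger set $\{\mathtt h+\eta>1/(4R)\}$. Fix an integer $K$. All constants below depend on finitely many derivatives of $\eta$. Let $\varphi(x,z)$ be the harmonic extension of $\psi$, evaluated at $y=\eta(x)+z$. For $-1/(4R)<z\le0$ it satisfies
\[
(\pa_z^2-S\pa_z+w^{-1}\Delta)\varphi=0,\qquad S:=w^{-1}(2\nabla\eta\cdot\nabla+\Delta\eta),
\]
and $G(\eta)\psi=(w\pa_z\varphi-\nabla\eta\cdot\nabla\varphi)|_{z=0}$.

There is $P\in\mR^1$, with principal symbol $(\mathsf g+\ii\nabla\eta\cdot\xi)/w$, such that
\[
E:=(S-P)P-w^{-1}\Delta\in\mR^{-K}.
\]
Indeed this symbol solves the equation at the leading order. The lower orders are removed one at a time, dividing the error by the principal symbol $-2\mathsf g/w$ of $S-2P$.

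The function $\varrho:=(\pa_z-P)\varphi$ solves $\pa_z\varrho=(S-P)\varrho+E\varphi$, and the principal symbol of $S-P$ has real part $-\mathsf g/w$. Take $\psi=e^{\ii j'\cdot x}$. Then $|\varphi|\le1$ by the maximum principle, and $\|\varrho\|_K\le C$ at $z=-1/(8R)$ by interior estimates. G\aa rding's and Gronwall's inequalities give $\|\varrho(0)\|_K\le C$.

Set $G_K:=wP-\nabla\eta\cdot\nabla\in\Op(\mathsf g)+\mR^0$ and $\mathsf E:=G(\eta)-G_K$. Since $\mathsf E\psi=w\varrho(0)$, the matrix entries of $\mathsf E$ satisfy $|\mathsf E_{jj'}|\le C\la j\ra^{-K}$. When $|j'|>2|j|$ we use instead the symmetry of $G(\eta)$, and the rapid off-diagonal decay of the matrix of $G_K$. In all cases we obtain
\begin{equation}\label{entries}
|\mathsf E_{jj'}|\le C(1+|j|+|j'|)^{1-K}.
\end{equation}

It remains to differentiate in $\eta$. Flatten the whole domain by $y=z+(1+z/\mathtt h)\eta(x)$. The Dirichlet form becomes a uniformly elliptic form whose coefficients are smooth functions of $(z,\eta,\nabla\eta)$. By the Lax--Milgram lemma, $\eta\mapsto G(\eta)$ is smooth from $C^1$ into $\mathcal L(H^{1/2},H^{-1/2})$, with all derivatives bounded in terms of $R$ and $\|\eta\|_{C^1}$. So all the $\eta$-derivatives of $\mathsf E_{jj'}$ are $O((1+|j|+|j'|)^2)$.

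We interpolate the bound for the $(l+1)$-th derivative with \eqref{entries}, using the Landau--Kolmogorov inequality on short segments centered at points of $\mO$. The $l$-th derivative of $\mathsf E_{jj'}$ is then $O((1+|j|+|j'|)^{2-(K-1)/(l+1)})$. Given $l$ and a seminorm of $OPS^0$, this controls that seminorm once $K$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ww}}

By Lemma \ref{lem:DN}, the vector field of \eqref{ww} and the functions $B,V,\mathfrak a$ are regular on $\mO$. In particular (H1) holds. We use the shape derivative formula of Lannes \cite[Chapter 3]{La},
\[
dG(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\dv(V\zeta).
\]
Omit for the moment the constant $c(t)$. With $\zeta=v_1$ and $\phi=v_2-B\zeta$, the linearization of \eqref{ww} is
\begin{align*}
\dot\zeta&=G(\eta)\phi-\dv(V\zeta),\\
\dot v_2&=-\zeta-V\cdot\nabla v_2+B\dot\zeta+BV\cdot\nabla\zeta+\kappa\dv(\mathsf c\nabla\zeta),
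\end{align*}
where $\mathsf c:=w^{-1/2}I-w^{-3/2}\nabla\eta\otimes\nabla\eta$ is positive definite. This is \eqref{lin} with
\[
\mV=V\cdot\nabla,\qquad G=G(\eta),\qquad A=\mathfrak a-\kappa\dv(\mathsf c\nabla\,\cdot\,),\qquad\alpha=1 .
\]
If $\kappa>0$, we take $\beta=2$ and $\mathsf a=1+\kappa\,\mathsf c\xi\cdot\xi$. If $\kappa=0$, we take $\beta=0$ and $A=\mathsf a=\vartheta(\mathfrak a)$, where $\vartheta\ge1/(2R)$ is smooth and equals the identity on $[1/R,\infty)$. This does not change $A$ on $\mU$. So Proposition \ref{prop:red} applies.

The constant $c(t)$ adds to the linearized operator a term $\ell(v)\,(0,1)$, where $-\ell(v)$ is the average of the above expression for $\dot v_2$. By transposition $\ell$ is the pairing with a function bounded in $H^1$. Hence $|\ell(v)|^2\le Cq_u(v)$, and (H3) persists by Lemma \ref{lem:bessel}-$(ii)$. Theorem \ref{thm:abs} concludes the proof. \qed

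\section{The Euler equation}\label{sec:euler}

Let $\mathcal K:=(-\Delta)^{-1}$, extended by zero on the constants, and $\nabla^\perp:=(-\pa_2,\pa_1)$. The vector field of \eqref{euler} satisfies (H1) with $m=1$, $\mu=3$, uniformly in $\nu$, and
\[
L_\om v=-\mathbf u\cdot\nabla v-\nabla^\perp\om\cdot\nabla\mathcal Kv+\nu\Delta v .
\]

\subsection{The metric}

Let $\theta\in(0,1]$ be a small constant, to be fixed in Lemma \ref{lem:visc}. Let $\gamma^\tau=\gamma_\om^\tau$ be the area-preserving flow of $\theta\nabla^\perp\om$. In this section $B$ denotes its self-adjoint generator:
\[
B:=-\ii\theta\,\nabla^\perp\om\cdot\nabla,\qquad e^{\ii\tau B}v=v\circ\gamma^\tau .
\]
Choose an even $\chi\in C_0^\infty(-1,1)$ with $\hat\chi\ge0$ and $\hat\chi(0)>0$, where $\hat\chi(b):=\int\chi(\tau)e^{\ii\tau b}d\tau$. Put
\[
k(\tau):=\int_{|\tau|}^\infty\frac{\chi(t)}t\,dt,\qquad\sigma(b):=\int_0^b\hat\chi(b')\,db',\qquad g(b):=\hat k(b)=\frac{\sigma(b)}b .
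\]
The last equality follows from Fubini's theorem. The function $k$ is even, integrable and supported in $[-1,1]$, and $g(b)$ is comparable to $\la b\ra^{-1}$. We define
\begin{equation}\label{qE}
q_\om(v,w):=(g(B)v,w)=\int k(\tau)\,(v\circ\gamma^\tau,w)\,d\tau .
\end{equation}
We have $\la B\ra^2\le C\la D\ra^2$ as quadratic forms. The square root is operator monotone and the inverse reverses inequalities, so
\begin{equation}\label{qbounds}
c\|v\|_{-1/2}^2\le q_\om(v)\le C\|v\|_0^2 .
\end{equation}
Also $|\gamma_\om^\tau-\gamma_{\om'}^\tau|\le C\|\om-\om'\|_{C^1}$ for $|\tau|\le1$. Hence (H2) holds.

Let $q'_\varpi$ be the derivative of $q_\om$ with respect to $\om$ in the direction $\varpi$. If $\Psi$ is an area- and orientation-preserving diffeomorphism, then $\gamma^\tau_{\om\circ\Psi}=\Psi^{-1}\circ\gamma_\om^\tau\circ\Psi$. Therefore $q_{\om\circ\Psi}(v\circ\Psi,w\circ\Psi)=q_\om(v,w)$. Differentiating along the flow of a divergence-free field $\mathbf z$, we find
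\begin{equation}\label{cov}
q'_{\mathbf z\cdot\nabla\om}(v,w)+q_\om(\mathbf z\cdot\nabla v,w)+q_\om(v,\mathbf z\cdot\nabla w)=0 .
\end{equation}
By \eqref{cov} with $\mathbf z=\mathbf u$, the transport terms cancel in \eqref{def r}. Since $g(B)B=\sigma(B)$, and $\ii\sigma(B)$ is real and skew-symmetric, we are left with $r=r_0+\nu r_1$, where
\begin{equation}\label{r0r1}
r_0(v):=-\theta^{-1}\big(\ii[\sigma(B),\mathcal K]v,v\big),\qquad r_1(v):=q'_{\Delta\om+f}(v,v)+2q_\om(v,\Delta v).
\end{equation}

\subsection{The viscous term}

\begin{lemma}\label{lem:visc}
If $\theta$ is small enough, depending on $R$, then $r_1(v)\le C\|v\|_{-3}^2$.
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $\theta$, and $q_\om(\nabla v):=\sum_iq_\om(\pa_iv)$. By the variational equation, the derivative of $\gamma^\tau(x)$ in the direction $\varpi$ has the form $\tau a(\tau,x)$, with $\|a\|_{C^1([-1,1]\times\T^2)}\le C\theta\|\varpi\|_{C^2}$. Thus
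\[
q'_\varpi(v,w)=\sum_i(J_i\pa_iv,w),\qquad J_i:=\int\tau k(\tau)\,a_i(\tau,\cdot)\,e^{\ii\tau B}d\tau .
\]
The function $\tau k$ is absolutely continuous, with $(\tau k)'=k-\chi\in L^1$. An integration by parts in $\tau$ shows that $J_iB$ is bounded on $L^2$ by $C\|a\|_{C^1}$. The same bound holds for $J_i$ and for $[B,J_i]$, and hence for $J_i\la B\ra$ and $\la B\ra J_i$. By interpolation it holds for $\la B\ra^{1/2}J_i\la B\ra^{1/2}$. In other words,
\[
|q'_\varpi(v,w)|\le C\theta\|\varpi\|_{C^2}\,q_\om(\nabla v)^{1/2}q_\om(w)^{1/2}.
\]
By \eqref{cov} with constant $\mathbf z$, we have $q_\om(v,\Delta v)=-q_\om(\nabla v)-\sum_iq'_{\pa_i\om}(v,\pa_iv)$. So, for $\theta$ small and by \eqref{qbounds},
\[
r_1(v)\le-q_\om(\nabla v)+Cq_\om(v)\le-c\|\nabla v\|_{-1/2}^2+C\|v\|_0^2\le C'\|v\|_{-3}^2 .\qedhere
\]
\end{proof}

From now on $\theta$ is fixed.

\subsection{The inviscid term}

For $N=1,2,4,\dots$, let $P_N$ be the projector on the modes with $N\le\la j\ra<2N$.

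\begin{lemma}\label{lem:HS}
If $a$ is a first or second derivative of $\om$, then
\[
\|\la B\ra^{-1}aP_N\|_{\rm HS}^2\le CN^{7/4}\log(2N).
\]
\end{lemma}

\begin{proof}
Let $M:=N^{3/4}$. For $\la j\ra<2N$ put $b_j(x):=\theta\nabla^\perp\om(x)\cdot j$ and $\phi_j:=a/(b_j-\ii M)$. Then
\[
ae^{\ii j\cdot x}=(B-\ii M)(\phi_je^{\ii j\cdot x})-(B\phi_j)e^{\ii j\cdot x},\qquad|B\phi_j|\le C(M^{-1}+NM^{-2})\le CN^{-1/2}.
\]
Since $\la B\ra^{-1}(B-\ii M)$ has norm at most $2M$,
\begin{equation}\label{one mode}
\|\la B\ra^{-1}(ae^{\ii j\cdot x})\|_0^2\le C\int a^2\frac{M^2}{M^2+b_j^2}\,dx+\frac CN .
\end{equation}
Write $a=p$ or $a=\pa_ip$, where $p$ is a first derivative of $\om$. As a function of one of the two components of $j$, the number $b_j(x)$ runs through an arithmetic progression of step $\theta|p(x)|$. Comparing the sum with an integral, and setting $\delta:=M/N=N^{-1/4}$, we get
\[
\sum_{\la j\ra<2N}\frac{M^2}{M^2+b_j^2}\le CN\Big(1+\min\Big\{N,\frac M{|p|}\Big\}\Big)\le CN+\frac{CN^2\delta}{\sqrt{\delta^2+p^2}} .
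\]
Clearly $\int p^2(\delta^2+p^2)^{-1/2}dx\le C$. Moreover, integrating by parts,
\[
\int\frac{(\pa_ip)^2}{\sqrt{\delta^2+p^2}}\,dx=-\int\pa_i^2p\ \operatorname{arsinh}(p/\delta)\,dx\le C\log(2/\delta).
\]
The lemma follows by summing \eqref{one mode} over $j$.
\end{proof}

\begin{lemma}\label{lem:trace}
$[\sigma(B),\mathcal K]=\la B\ra^{-1/2}\,\mathcal T\,\la B\ra^{-1/2}$, with $\|\mathcal T\|_{\rm tr}\le C$.
\end{lemma}

\begin{proof}
We use a double operator integral, as in \cite{BS}. Write
\begin{equation}\label{factor}
\sigma(b)-\sigma(b')=\la b\ra^{-3/2}\la b'\ra^{-3/2}\,\varphi(b,b')\,(b-b')\la b-b'\ra^6,
\end{equation}
where
\[
\varphi(b,b'):=\frac{\la b\ra^{3/2}\la b'\ra^{3/2}}{\la b-b'\ra^6}\int_0^1\hat\chi\big(b'+t(b-b')\big)\,dt .
\]
For $b''$ between $b$ and $b'$ we have $\la b''\ra^{-6}\le C\la b-b'\ra^6\la b\ra^{-3}\la b'\ra^{-3}$. Since $\hat\chi$ is a Schwartz function, $\varphi$ and its derivatives are $O(\la b\ra^{-3/2}\la b'\ra^{-3/2})$. So $\varphi\in H^2(\R^2)$, and
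\[
\varphi(b,b')=\iint\check\varphi(\tau,\tau')e^{\ii(\tau b+\tau'b')}\,d\tau\,d\tau'\quad\text{with }\check\varphi\in L^1(\R^2).
\]

On the space of Hilbert--Schmidt operators, left and right multiplication by $B$ are commuting self-adjoint operators. Their difference is $\mathrm{ad}_B=[B,\cdot\,]$. All the commutators $\mathrm{ad}_B^l\mathcal K$ belong to $OPS^{-2}$, so on $\T^2$ they are Hilbert--Schmidt. Thus $\mathcal K$ lies in the domain of every power of $\mathrm{ad}_B$. The joint functional calculus, applied to \eqref{factor}, gives the factorization in the statement with
\[
\mathcal T=\iint\check\varphi(\tau,\tau')\,e^{\ii\tau B}\la B\ra^{-1}[B,\tilde{\mathcal K}]\la B\ra^{-1}e^{\ii\tau'B}\,d\tau\,d\tau',\qquad\tilde{\mathcal K}:=(1+\mathrm{ad}_B^2)^3\mathcal K\in\mR^{-2}.
\]
It is therefore enough to bound the trace norm of $\la B\ra^{-1}[B,\tilde{\mathcal K}]$.

The principal symbol of $[B,\tilde{\mathcal K}]$ is a Poisson bracket with $\theta\nabla^\perp\om\cdot\xi$. Hence $[B,\tilde{\mathcal K}]=\mathcal K_0+\sum_la_l\mathcal K_l$, a finite sum in which $\mathcal K_0\in\mR^{-3}$, $\mathcal K_l\in\mR^{-2}$, and each $a_l$ is a first or second derivative of $\om$. We have $\|\mathcal K_0\|_{\rm tr}\le C\|\la D\ra^{-3}\|_{\rm tr}<\infty$ and $\|P_N\mathcal K_l\|_{\rm HS}\le C/N$. By Lemma \ref{lem:HS},
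\[
\|\la B\ra^{-1}a_l\mathcal K_l\|_{\rm tr}\le\sum_N\|\la B\ra^{-1}a_lP_N\|_{\rm HS}\,\|P_N\mathcal K_l\|_{\rm HS}\le C\sum_NN^{-1/8}\sqrt{\log(2N)} .
\]
The last sum runs over dyadic $N$, so it converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
Let $(e_k)$ be $q_\om$-orthonormal. The functions $g(B)^{1/2}e_k$ are orthonormal in $L^2$, and $(g(B)\la B\ra)^{-1/2}$ is bounded. By \eqref{r0r1} and Lemma \ref{lem:trace}, $\sum_kr_0(e_k)\le C\|\mathcal T\|_{\rm tr}\le C$. By Lemma \ref{lem:visc}, \eqref{qbounds} and Lemma \ref{lem:bessel}-$(i)$ with $J=I$, $\sigma=-1$, we also have $\sum_kr_1(e_k)\le C$.

Thus (H3) holds with a constant $\Lambda$ which depends only on $R$ and $f$, and not on $\nu\in[0,1]$. Theorem \ref{thm:abs} gives $h(\mU)\le\Lambda$.
\end{proof}

\end{document}
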